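\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{case}{Case}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Long Dehn Fillings of Virtually Special Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be virtually compact special and hyperbolic relative to virtually abelian subgroups. We prove that every sufficiently long Dehn filling of $G$ is virtually compact special. This settles the abelian case of a question of Agol and Wise, whose answer for general peripheral subgroups is negative. In particular, all long Dehn fillings of cusped arithmetic hyperbolic $n$--manifolds have linear fundamental groups. We also show that the groups of these cusped manifolds contain convex cocompact subgroups of cohomological dimension $n-1$.

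The proof constructs codimension one subgroups without parabolic elements. Combination and filling theorems move the main step to a hyperbolic quotient, where a theorem of Shepherd applies.
\end{abstract}
\maketitle

\section{Main Results}

A group is \emph{virtually compact special} if some finite index subgroup is the fundamental group of a compact special cube complex \cite{HW08}. Such a group is linear over $\ZZ$, and so residually finite. Let $G$ be hyperbolic relative to $\mc P=\{P_1,\dots,P_m\}$. Normal subgroups $N_i\lhd P_i$ determine the \emph{Dehn filling} $G/\ncl{N_1,\dots,N_m}$. A statement holds for all \emph{sufficiently long} fillings if it holds whenever the $N_i$ avoid a certain finite subset of $G\setminus\{1\}$. It holds for all \emph{sufficiently deep} fillings if it holds whenever each $N_i$ lies in a certain finite index subgroup of $P_i$. For $P_i=\langle g\rangle$ and $N_i=\langle g^n\rangle$, the first condition asks that $n$ be large, and the second that $n$ be divisible by a given integer.

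Relative hyperbolicity survives all sufficiently long fillings \cite{GM08,Os07}. Specialness is known to survive the deep ones.

\begin{theorem}\cite[Theorem 15.6]{Wi21}\label{t:wise}
Let $G$ be virtually compact special and hyperbolic relative to virtually abelian subgroups. Every sufficiently deep filling in which each $P_i/N_i$ is finite or virtually $\ZZ$ is hyperbolic and virtually compact special.
\end{theorem}

Depth is also assumed in Wise's Malnormal Special Quotient Theorem \cite{Wi21} and in its extensions \cite{AGM16,Ei}. Agol \cite{Ag14} and Wise \cite{Wi14} asked whether length would suffice there. Lubotzky, Manning and Wilton \cite{LMW19} showed that in general it does not, by finding long fillings with property (T). Their peripheral subgroups contain non-abelian free groups. As far as we know, the question has remained open for abelian peripheral subgroups, which is the setting of Thurston's Dehn surgery theorem. We answer it, with no restriction on the groups $P_i/N_i$.

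\begin{theorem}\label{t:main}
Let $G$ be virtually compact special and hyperbolic relative to virtually abelian subgroups. Then every sufficiently long Dehn filling of $G$ is virtually compact special.
\end{theorem}

By the Tits alternative, this covers every peripheral structure on such a group whose members contain no non-abelian free group. Here are two consequences.

\begin{corollary}\label{c:powers}
Let $G$ be a torsion free hyperbolic group acting geometrically on a CAT(0) cube complex. Let $g_1,\dots,g_k\in G\setminus\{1\}$, with no non-trivial power of one conjugate to a power of another. If $n_1,\dots,n_k$ are all large enough, then $G/\ncl{g_1^{n_1},\dots,g_k^{n_k}}$ is virtually compact special, and $G$ has a finite quotient in which each $g_i$ has order exactly $n_i$.
\end{corollary}

The omnipotence theorems of \cite{Wi21,Sh23} give such finite quotients when the $n_i$ are multiples of a fixed integer.

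\begin{corollary}\label{c:mfds}
Let $M$ be a non-compact arithmetic hyperbolic $n$--manifold, $n\geq3$, whose cusp sections are tori. After finitely many slopes are excluded on each cusp, every closed manifold obtained by filling the cusps with copies of $D^2\times T^{n-2}$ has virtually compact special fundamental group.
\end{corollary}

For long slopes these closed manifolds carry non-positively curved metrics (see \cite{FM10}) and Einstein metrics \cite{An06,Ba12}. Results on deep fillings of arithmetic manifolds, such as those in \cite{PS24}, apply only to slopes which lie in a given finite index subgroup. Such a subgroup need not contain any primitive element.

A filling which is long but not deep can destroy a relatively quasiconvex subgroup that has parabolic elements; see the example in \cite[Section 4]{GM21}. Hyperplane stabilizers usually have parabolic elements, so we build a different cube complex.

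\begin{definition}
An element of $G$ is \emph{parabolic} if it has infinite order and is conjugate into some $P_i$. A subgroup is \emph{aparabolic} if it has no parabolic element.
\end{definition}

\begin{theorem}\label{t:sep}
Let $G$ be as in Theorem \ref{t:main}. Any two distinct points of the Bowditch boundary of $G$ are separated by the limit set of a torsion free, aparabolic, relatively quasiconvex subgroup.
\end{theorem}

\begin{corollary}\label{c:cc}
Every non-uniform arithmetic lattice in $\mathrm{SO}(n,1)$, $n\geq3$, contains a convex cocompact subgroup of cohomological dimension $n-1$. Its limit set can be chosen to separate any two given points of $\partial\HH^n$.
\end{corollary}

\begin{remark}
For cusped hyperbolic $3$--manifolds, Theorem \ref{t:sep} is known with closed quasi-Fuchsian surface groups \cite{CF19,KW21}, following \cite{MZ08,BC15}; see also \cite[Remark 1.8]{MR26}. From the work of Masters--Zhang, Baker--Cooper and Cooper--Futer we borrow the idea of taking the boundary of a union of cusps and cusped hypersurfaces that cross in every direction. Walls which turn along other walls appear in \cite{HsW15,FH21}. For $n\geq5$, the manifolds of Corollary \ref{c:mfds} have no closed totally geodesic hypersurfaces.
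\end{remark}

The subgroups of Theorem \ref{t:sep} yield the following action. It is relatively geometric in the sense of \cite{EG20}. The additional feature is that no parabolic element preserves a hyperplane.

\begin{theorem}\label{t:cub}
Let $G$ be as in Theorem \ref{t:main}. Then $G$ acts cocompactly on a CAT(0) cube complex $\Omega$ so that
\begin{enumerate}
\item hyperplane stabilizers are aparabolic and relatively quasiconvex,
\item cubes of positive dimension have finite stabilizers, and
\item the infinite vertex stabilizers are the conjugates of the infinite $P_i$.
\end{enumerate}
\end{theorem}

The main case of Theorem \ref{t:main} follows by taking a quotient of $\Omega$, as in \cite{GM23}.

\begin{proof}[Proof of Theorem \ref{t:main} when every $P_i/N_i$ is finite]
Let $K$ be the kernel of an arbitrary filling. Suppose $P_i$ is infinite, and let $v$ be a vertex with stabilizer $P_i$. The link of $v$ is locally finite, and $P_i$ acts on it properly and cocompactly. So only finitely many conjugacy classes of $P_i$ move some vertex of the link a distance at most $3$. If the filling is long enough, $N_i$ contains none of these but the identity. By Theorem \ref{t:fill} below, we may also assume that $K\cap P_i=N_i$ and that $K$ meets each finite cell stabilizer trivially.

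Each vertex link of $\Omega/K$ is then the quotient of a flag complex by a group whose non-trivial elements move all vertices a distance at least $4$. Hence it is flag. Also $\Omega/K$ is simply connected, because $K$ is generated by elements with fixed points. Therefore $\Omega/K$ is CAT(0).

If every $P_i/N_i$ is finite, then $G/K$ is hyperbolic and acts geometrically on $\Omega/K$. By Agol's theorem \cite{Ag13} it is virtually compact special.
\end{proof}

The proof of Theorem \ref{t:sep} is an induction along a hierarchy. Each step needs a widely spaced family of walls which nevertheless cuts every cusp. To find it we use the method of Manning and Mart\'inez-Pedroza \cite{MM10}: enlarge a relatively quasiconvex subgroup to a fully quasiconvex one by amalgamating parabolic subgroups, fill, and solve the problem in the hyperbolic quotient.

Section \ref{s:prelim} collects the results we quote. Section \ref{s:comb} contains the combination and filling argument. We prove Theorem \ref{t:sep} in Section \ref{s:walls}, Theorems \ref{t:cub} and \ref{t:main} in Section \ref{s:cub}, and the corollaries in Section \ref{s:app}. Appendix \ref{a:sparse} proves a lemma on unions of quasiconvex sets.

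\section{Preliminaries}\label{s:prelim}

\subsection{Relative hyperbolicity}
All relatively hyperbolic groups below are finitely generated, with virtually abelian peripheral subgroups. Long fillings do not affect finite peripheral subgroups, so we discard these.

Let $X$ be the cusped space of $(G,\mc P)$ \cite{GM08}. It is a locally finite hyperbolic graph, obtained by attaching a horoball to each peripheral coset in a Cayley graph. The \emph{depth} of a vertex is its distance from $G$, and $\partial X$ is the Bowditch boundary. Horoballs correspond to parabolic points $p\in\partial X$. For $H\leq G$ we write $H_p$ for the stabilizer of $p$ and $\Lambda H$ for the limit set. \emph{Quasiconvex} subgroup will mean relatively quasiconvex subgroup. We use the following facts.

\begin{enumerate}
\item[(Q1)] $H$ is quasiconvex if and only if, for $x\in X$ and each $d$, the vertices of depth at most $d$ on geodesics with endpoints in $Hx$ lie within bounded distance of $Hx$ \cite{Hr10}.
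\item[(Q2)] $H$ is quasiconvex if and only if it is finitely generated and undistorted. An intersection of two quasiconvex subgroups is quasiconvex. A quasiconvex subgroup $H$ is hyperbolic relative to representatives of the finitely many $H$--conjugacy classes of infinite groups $H_p$ \cite{Hr10}.
\item[(Q3)] If a quasiconvex subgroup acts cocompactly on a tree with quasiconvex edge stabilizers, its vertex stabilizers are quasiconvex \cite{BiW13}.
\item[(Q4)] For quasiconvex $H$ there is a $d$ such that, if a geodesic with endpoints in $H$ reaches depth $d$ in the horoball at $p$, then $H_p$ is infinite \cite[Proposition A.6]{MM10}. Thus, if $H$ is also aparabolic, its orbits are quasiconvex in $X$ and $\Lambda H$ contains no parabolic point.
\item[(Q5)] If $x_n,y_n\in G$ converge to distinct points of $\partial X$, then uniform quasigeodesics of the Cayley graph from $x_n$ to $y_n$ all meet one finite set \cite[Section 8]{Hr10}, \cite{Ge12}.
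\end{enumerate}

\begin{theorem}\cite{Os07,GM08}\label{t:fill}
Let $F\subset G$ be finite. For all sufficiently long fillings $\pi\colon G\to\bar G$, the map $\pi$ is injective on $F$, the groups $P_i/N_i$ embed in $\bar G$, and $\bar G$ is hyperbolic relative to their images.
\end{theorem}

In the next two theorems $V$ is torsion free and hyperbolic relative to free abelian subgroups $P_1,\dots,P_m$. The first is the construction which proves \cite[Theorem 1.7]{MM10}. It rests on \cite{MP09}.

\begin{theorem}\cite{MM10}\label{t:full}
Let $A\leq V$ be quasiconvex, and let $p_1,\dots,p_k$ represent the $A$--orbits of parabolic points $p$ with $A_p\neq1$. There are finite index subgroups $R_l\leq V_{p_l}$, containing $A_{p_l}$, such that $H=\langle A,R_1,\dots,R_k\rangle$ is quasiconvex and is the amalgam of $A$ with the $R_l$ along the $A_{p_l}$. Every parabolic element of $H$ is conjugate in $H$ into some $R_l$.
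\end{theorem}

\begin{theorem}\cite[4.3--4.6]{GM21}\label{t:wide}
Let $H\leq V$ be quasiconvex. There is an integer $e>0$ such that every filling $\pi\colon V\to\bar V$ with $N_i\leq eP_i$ has these properties.
\begin{enumerate}
\item $\pi(H)$ is quasiconvex. In the cusped space of $\bar V$, each geodesic with endpoints in $\pi(H)$ lies uniformly close to the image of a geodesic with endpoints in $H$.
\item $H\cap\ker\pi$ is generated by the intersections of $H$ with the conjugates of the $N_i$.
\end{enumerate}
\end{theorem}

This is proved in \cite{GM21} for sufficiently long and \emph{$H$--wide} fillings. Both conditions ask that $s\notin D+N_i$ for finitely many pairs $D\leq P_i$, $s\in P_i\setminus D$. They hold when $N_i\leq eP_i$ for suitable $e$, since $\bigcap_e(D+eP_i)=D$.

\subsection{Special groups}
A hyperbolic group is virtually compact special if and only if it acts geometrically on a CAT(0) cube complex. For every such action, some finite index subgroup acts freely with special quotient \cite{Ag13,BW12}. We need three more results.

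\begin{theorem}\cite[Theorem 1.3]{CDW12}\label{t:qcerf}
Let $V$ be the fundamental group of a compact special cube complex, and suppose it is hyperbolic relative to abelian subgroups. Then quasiconvex subgroups of $V$ are virtual retracts, and so are separable.
\end{theorem}

\begin{theorem}\cite[Theorem 1.6]{Sh23}\label{t:shep}
Let $J$ be a virtually compact special hyperbolic group. Let $T,A\leq J$ be undistorted subgroups such that $T$ has finite intersection with every conjugate of $A$. There are a finite index subgroup $\dot J\lhd J$ and a homomorphism $\dot J\to T$ which is the identity on $\dot J\cap T$ and kills $\dot J\cap gAg^{-1}$ for every $g\in J$.
\end{theorem}

\begin{theorem}\cite[Theorems 15.1 and 15.13]{Wi21}\label{t:hier}
Let $V$ be torsion free and hyperbolic relative to abelian subgroups. Suppose $V$ splits as a finite graph of virtually compact special groups, with aparabolic quasiconvex edge groups. Then $V$ is virtually compact special.
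\end{theorem}

The last theorem is used only for fillings in which some $P_i/N_i$ is infinite.

\section{Combination, Filling, and Maps to $\ZZ$}\label{s:comb}

In this section $V$ is the fundamental group of a compact special cube complex, and is hyperbolic relative to free abelian subgroups $P_1,\dots,P_m$. Fix homomorphisms $h_i\colon P_i\to\ZZ$, some of which may be zero. Call $A\leq V$ \emph{level} if it is quasiconvex and $h_i(P_i\cap vAv^{-1})=0$ for all $i$ and all $v\in V$.

\begin{proposition}\label{p:height}
Let $A_1,\dots,A_s$ be level. There are a finite index subgroup $V_1\lhd V$ and a homomorphism $\phi\colon V_1\to\ZZ$ such that, for all $v\in V$,
\begin{enumerate}
\item $\phi(V_1\cap vA_jv^{-1})=0$ for every $j$, and
\item $\phi(V_1\cap vP_iv^{-1})\neq0$ whenever $h_i\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge each $A_j$ to a group $H_j$ by Theorem \ref{t:full}. Let $\pi\colon V\to\bar V$ be the filling with $N_i=e\ker h_i$. We take $e$ so divisible that Theorems \ref{t:wise} and \ref{t:fill} apply, and that Theorem \ref{t:wide} applies to every $A_j$ and $H_j$. Then $\bar V$ is hyperbolic and virtually compact special, and each $\pi(A_j)$ is undistorted.

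We claim that $\pi(A_j)$ is aparabolic. Write $A=A_j$ and $H=H_j$, and suppose that an infinite subgroup of $\pi(A)$ preserves a horoball $\bar O$. Geodesics with endpoints in $\pi(A)$ then reach arbitrarily large depth in $\bar O$. By Theorem \ref{t:wide}(1) and (Q4), $\bar O$ is the image of the horoball at a point $p$ with $A_p\neq1$. After translating by $A$, we have $p=p_l$ in the notation of Theorem \ref{t:full}.

Let $h\colon V_p\to\ZZ$ be the conjugate of the appropriate $h_i$. It vanishes on $A_p$, and $H$ is an amalgam. So there is a homomorphism $\theta\colon H\to\ZZ$ which equals $h$ on $R_l$ and vanishes on $A$ and on the other $R_{l'}$. By Theorem \ref{t:wide}(2), $\theta$ descends to $\pi(H)$. There it kills $\pi(A)$, while its restriction to $\pi(R_l)$ has finite kernel. Thus $\pi(A)\cap\pi(R_l)$ is finite. But $\pi(R_l)$ has finite index in the stabilizer of $\bar O$. This contradiction proves the claim.

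Let $J$ be the free product of $\bar V$ with the free group on $x_1,\dots,x_s$. Let $A^*\leq J$ be generated by the groups $x_j\pi(A_j)x_j^{-1}$. It is their free product and is undistorted. An element of $A^*$ which is conjugate into $\bar V$ is conjugate into one of these factors. If $h_i\neq0$, choose $t_i\in P_i$ with $h_i(t_i)\neq0$. By the claim, Theorem \ref{t:shep} applies to $T=\langle\pi(t_i)\rangle\cong\ZZ$ and $A^*$.

Pull the resulting homomorphisms back to a common finite index subgroup $V_1\lhd V$, and take all their conjugates under $V$. We get finitely many homomorphisms $V_1\to\ZZ$ satisfying (1). Each subgroup in (2) survives under one of them, and these subgroups form finitely many $V_1$--conjugacy classes. An integer linear combination which avoids finitely many proper subspaces therefore satisfies (1) and (2).
\end{proof}

We now use $\phi$ to move cosets apart. Fix a level subgroup $A_0$, and a level subgroup $A_i$ for each $i$ with $h_i\neq0$. Let $F=F^{-1}$ be a finite subset of $V$ containing $1$. Say that $vA_i$ and $wA_j$ are \emph{close} if $v^{-1}w\in A_iFA_j$. Cosets with different indices are regarded as distinct.

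\begin{proposition}\label{p:cosets}
There are a finite index subgroup $V_2\leq V$ and a $V_2$--invariant set $\mc A$ of cosets $vA_i$ such that
\begin{enumerate}
\item no two distinct members of $\mc A$ are close,
\item $A_0\in\mc A$, and
\item if $h_i\neq0$ and $v\in V$, then $vuA_i\in\mc A$ for some $u\in P_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V_1$ and $\phi$ from Proposition \ref{p:height}. By Theorem \ref{t:qcerf} we may shrink $V_1$, keeping it normal, so that $F\cap V_1A_i\subset A_i$ for all $i$. Then distinct cosets in one $V_1$--orbit are not close.

List the pairs $(i,V_1vP_i)$ with $h_i\neq0$ as $(i_b,V_1v_bP_{i_b})$, for $1\leq b\leq N$. Put $Z_0=A_0$ and $Z_b=v_bA_{i_b}$. Choose $t_b\in V_1\cap v_bP_{i_b}v_b^{-1}$ with $\phi(t_b)\neq0$. For $a<b$ let
\[
\Delta_{ab}=\{\phi(x): x\in V_1,\ Z_a\text{ is close to }xZ_b\}.
\]
The elements $x$ in question form finitely many double cosets of $V_1\cap\Stab(Z_a)$ and $V_1\cap\Stab(Z_b)$. Since $\phi$ kills both groups, $\Delta_{ab}$ is finite. Replacing $Z_b$ by $t_b^cZ_b$ translates $\Delta_{ab}$ by $-c\phi(t_b)$. Doing so for $b=1,\dots,N$ in turn, we arrange that no $\Delta_{ab}$ contains $0$. Each $Z_b$ still has the form $v_buA_{i_b}$ with $u\in P_{i_b}$.

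Let $\ell$ be a prime exceeding the absolute values of all the $\phi(t_b)$ and of all elements of the $\Delta_{ab}$. Put $V_2=\phi^{-1}(\ell\ZZ)$, and let $\mc A$ be the union of the $V_2$--orbits of $Z_0,\dots,Z_N$. Then (1) and (2) hold. Also $V_1=V_2\langle t_b\rangle$, so $V_1v_bP_{i_b}=V_2v_bP_{i_b}$. This gives (3).
\end{proof}

\section{Construction of Aparabolic Walls}\label{s:walls}

Let $G$ be as in Theorem \ref{t:main}, and let $r\geq1$ bound the ranks of its peripheral subgroups. Fix an integer $\delta\geq1$ such that geodesic triangles with vertices in $X\cup\partial X$ are $\delta$--slim.

\subsection{Sparse families}
Given an integer $L$, let $B_p$ be the part of the horoball at $p$ of depth at least $2L$. For large $L$ it is convex \cite[Lemma 3.26]{GM06}. A family of $2\delta$--quasiconvex subsets of $X$ is \emph{sparse} if no ball of radius $L$, centered at depth at most $2L$, meets two of its members.

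Suppose we are given sparse families $\mc Y_0,\dots,\mc Y_r$. Suppose also that some of the $B_p$ are declared \emph{blocked}, and that each blocked one is at distance more than $2L$ from all members of $\mc Y_1,\dots,\mc Y_r$. The \emph{pieces} are the members of the $\mc Y_k$ and the unblocked $B_p$. A \emph{junction} is a vertex which lies in no blocked $B_p$ and is within $10\delta$ of two distinct pieces. These pieces are then \emph{adjacent}. A \emph{cluster} is a class of the equivalence relation generated by adjacency.

\begin{lemma}\label{l:sparse}
There are constants $\kappa$ and $L\geq100(\kappa+\delta)$, depending only on $\delta$ and $r$, with the following property. Let $x$ and $y$ lie in pieces $Y$ and $Y'$ of one cluster, and let $[x,y]$ be a geodesic.
\begin{enumerate}
\item $[x,y]$ lies within $\kappa$ of the union of the cluster.
\item If $Y\neq Y'$, some junction lies within $\kappa$ of $[x,y]$.
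\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{a:sparse}. We fix these values of $\kappa$ and $L$.

\subsection{Hulls, chambers and walls}
Let $\Gamma\leq G$ have finite index and act freely on a CAT(0) cube complex $\Sigma$ with compact special quotient. Each $\Gamma_p$ is a virtually abelian subgroup of a right-angled Artin group, so it is free abelian. Choose a $\Gamma$--equivariant map $\iota\colon\Sigma^{(0)}\to G\subset X$. Choose also, equivariantly, a connected $\Gamma_p$--cocompact subgraph $F_p\subset\Sigma$ for each parabolic point $p$.

The \emph{hull} $\hat Y$ of a subcomplex $Y\subset\Sigma$ is the union of the geodesics of $X$ with endpoints in
\[
\iota(Y^{(0)})\cup\{p: F_p\cap Y\neq\emptyset\}.
\]
It is $2\delta$--quasiconvex, by slimness of quadrilaterals.

\begin{lemma}\label{l:hull}
Let quasiconvex subgroups $A,A'\leq\Gamma$ act cocompactly on subcomplexes $Y,Y'$.
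\begin{enumerate}
\item For each $d$, the vertices of $\hat Y$ of depth at most $d$ form finitely many $A$--orbits. In particular, each ball meets $\gamma\hat Y$ for only finitely many cosets $\gamma A$.
\item The $\gamma\in\Gamma$ for which some ball of radius $L$, centered at depth at most $2L$, meets both $\hat Y$ and $\gamma\hat Y'$ form finitely many double cosets $A\gamma A'$.
\item The $B_p$ within $2L$ of $\hat Y$ form finitely many $A$--orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in F_p\cap Y$, a ray from $\iota(y)$ to $p$ is uniformly close to a vertical ray. So only a bounded initial segment of it has depth at most $d+2\delta$. Each geodesic in $\hat Y$ lies within $2\delta$ of the union of at most two such rays and a geodesic with endpoints in $\iota(Y^{(0)})$. Now (Q1) gives (1), and (2) follows because the action is proper. Every geodesic in $\hat Y$ has a vertex of depth $0$. So if it comes within $2L$ of $B_p$, it does so at depth at most $2L$, and (3) follows from (1).
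\end{proof}

Hyperplane stabilizers are quasiconvex, hence separable. By Lemma \ref{l:hull}(2) we may replace $\Gamma$ by a finite index normal subgroup, keeping $\iota$ and the $F_p$, so that the following holds. If $\mc H_1,\dots,\mc H_s$ are the $\Gamma$--orbits of hyperplanes, then for each $j$ the hulls of the carriers of the hyperplanes in $\mc H_j$ form a sparse family.

The hyperplanes in $\mc H_j$ are disjoint, and $\Gamma$ acts without inversions on their dual tree $T_j$. The abelian group $\Gamma_p$ either fixes a point of $T_j$ or acts by translations on an axis. Let $h_{j,p}\colon\Gamma_p\to\ZZ$ be the signed translation length. The vertex set of $\Sigma$ embeds isometrically in $\prod_jT_j$ with the $\ell^1$ metric. Hence $\bigcap_j\ker h_{j,p}=1$.

For $I\subset\{1,\dots,s\}$, an \emph{$I$--chamber} is a component of the complement of the open carriers of the hyperplanes in $\bigcup_{j\in I}\mc H_j$. It is a convex subcomplex, and its stabilizer acts on it with compact special quotient. By (Q2), Section \ref{s:comb} applies to this stabilizer.

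For a set $W$ of vertices of a graph, $\partial W$ denotes the set of edges with exactly one endpoint in $W$. The \emph{sides} of $W$ are $W$ and its complement.

\begin{definition}
A \emph{wall} in a chamber $C$ is a set $W\subset C^{(0)}$, together with a quasiconvex subgroup $A\leq\Stab(C)$ preserving $W$, such that $\partial W$ is non-empty and consists of finitely many $A$--orbits. We equip each wall with a \emph{support}: a connected $A$--cocompact subcomplex of $C$ containing every cube which has an edge in $\partial W$. The hull of the wall is the hull of its support. The wall \emph{cuts} $g\in\Stab(C)$ if, for each vertex $x$ of $C$, the vertices $g^nx$ and $g^{-n}x$ lie on opposite sides for all large $n$.
\end{definition}

\subsection{Walls through one cusp}
The inductive statement is the following.

\begin{proposition}\label{p:exit}
Let $C$ be a chamber with stabilizer $V$, and suppose $h_{j,p}(V_p)\neq0$. There is a wall $(W,A)$ in $C$ such that
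\begin{enumerate}
\item every parabolic element of $A$ is conjugate in $V$ into $V_p\cap\ker h_{j,p}$, and
\item $W$ cuts every $g\in V_p$ with $h_{j,p}(g)\neq0$.
\end{enumerate}
\end{proposition}

We prove two lemmas first. The first turns single walls into sparse families.

\begin{lemma}\label{l:families}
Suppose Proposition \ref{p:exit} holds for the chamber $C$, for all $j$ and $p$. Let $V=\Stab(C)$, and let $\Theta$ be a ball in $X$ or one of the $B_p$. There are a finite index subgroup $V^*\leq V$ and families $\mc W_1,\dots,\mc W_r$ of walls in $C$ with these properties.
\begin{enumerate}
\item Each $\mc W_k$ is a finite union of $V^*$--orbits. Its hulls form a sparse family, and all lie at distance more than $2L$ from $\Theta$.
\item Every parabolic element of $V$ is cut by one of the walls, except, when $\Theta=B_p$, for the elements conjugate in $V$ into $V_p$.
\end{enumerate}
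\end{lemma}

\begin{proof}
Let $q$ range over representatives of the $V$--orbits of parabolic points with $V_q\neq1$, omitting the orbit of $p$ when $\Theta=B_p$. For each $q$, choose $r$ of the maps $h_{j,q}|_{V_q}$, allowing repetition, which are non-zero and jointly injective. Call them $h_q^1,\dots,h_q^r$. Let $(W_q^k,A_q^k)$ be the wall which Proposition \ref{p:exit} provides for $h_q^k$.

Fix $k$. Use the homomorphisms $h_q^k$ in Section \ref{s:comb}, with the zero homomorphism at the omitted point. The groups $A_q^k$ are level. So is $A_0$, which we take to be $V_p$ if $\Theta=B_p$ and trivial otherwise. Let the coset $vA_q^k$ stand for the wall $vW_q^k$. By Lemma \ref{l:hull} we can choose $F$ so large that two walls are close whenever their hulls violate sparseness, and that a wall is close to $A_0$ whenever its hull comes within $2L$ of $\Theta$. Proposition \ref{p:cosets} now gives a family $\mc W_k$ satisfying (1) for some finite index subgroup. Let $V^*$ be the intersection of these $r$ subgroups.

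An element as in (2) has the form $vgv^{-1}$ with $v\in V$ and $1\neq g\in V_q$. Choose $k$ with $h_q^k(g)\neq0$. The family $\mc W_k$ contains $vuW_q^k$ for some $u\in V_q$. Since $u$ commutes with $g$, this wall cuts $vgv^{-1}$.
\end{proof}

The second lemma extracts a new wall from the boundary of a cluster. Let $C'\subset C$ be chambers, and let $V^*$ have finite index in $\Stab(C')$. Let $\mc W_1,\dots,\mc W_r$ be families of walls in $C'$, each a finite union of $V^*$--orbits, whose hulls form sparse families $\mc Y_1,\dots,\mc Y_r$. Fix a $V^*$--invariant set of blocked horoballs, as in Lemma \ref{l:sparse}. We allow two choices of $\mc Y_0$.
\begin{enumerate}
\item[(a)] $C'=C$, and $\mc Y_0$ consists of the hulls of one more such family $\mc W_0$, which may be empty.
\item[(b)] $C$ is an $I$--chamber and $C'$ is an $(I\cup\{j\})$--chamber, where $j\notin I$. The family $\mc Y_0$ consists of the hulls of the carriers of those $E\in\mc H_j$ which cross $C$ and bound $C'$. Let $E^+$ be the set of vertices of $C$ separated from $C'$ by $E$. The \emph{support} of $E$ is the subcomplex of $C$ spanned by $E^+$ and the vertices of $C$ in the carrier of $E$.
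\end{enumerate}
In (b), the sets $E^+$ partition the vertices of $C$ outside $C'$, and each meets only its own support.

A \emph{region} is a maximal set of vertices of $C'$, no two of which are separated by a wall of any $\mc W_k$. For a cluster $\mc C$, let $U$ be the set of vertices in the supports of its pieces. (Horoballs have no support.) For a region $D$, let $\partial_DU$ be the set of edges of $\partial U$ with both endpoints in $D$.

\begin{lemma}\label{l:boundary}
Every support has all its vertices in $U$ or none, according as its piece lies in $\mc C$ or not. The sets $\partial_DU$ partition $\partial U$. Each non-empty $\partial_DU$ is the boundary of a wall $(W_D,A_D)$ in $C$, where $A_D\leq V^*$ preserves $\mc C$ and $D$.
\end{lemma}

\begin{proof}
If two supports share a vertex $x$, then $x\in C'$, and $\iota(x)$ is a junction lying in both hulls. This proves the first statement. It follows that a cube with an edge in $\partial U$ lies in no support. Such a cube lies in $C'$, and all its vertices lie in one region. So the sets $\partial_DU$ partition $\partial U$, and each square of $C$ has an even number of edges in $\partial_DU$. Since $C$ is simply connected, $\partial_DU=\partial W_D$ for a set $W_D$, unique up to taking the complement.

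Let $Q$ and $S$ be the stabilizers in $V^*$ of $\mc C$ and $D$. Let $A_D$ be the subgroup of $Q\cap S$, of index at most $2$, which preserves $W_D$. Orient the edges of $\partial_DU$ away from $U$. An element of $V^*$ which takes one of these oriented edges to another preserves both $\mc C$ and $D$. Since $V^*$ acts cocompactly on $C'$, the set $\partial_DU$ consists of finitely many $A_D$--orbits. By (Q2), it remains to show that $Q$ and $S$ are quasiconvex.

Fix $o$ in a piece of $\mc C$. Let $y$ be a vertex of depth at most $d$ on a geodesic with endpoints in $Qo$. By (Q1), $y$ is a bounded distance from $vo$ for some $v\in V^*$. By Lemma \ref{l:sparse}(1), $y$ is within $\kappa$ of a piece of $\mc C$. So the cluster $v^{-1}\mc C$ meets a fixed ball about $o$. By Lemma \ref{l:hull}(1) only finitely many clusters do so. Hence $v$ lies in one of finitely many right cosets of $Q$, and $y$ is a bounded distance from $Qo$. Thus $Q$ is quasiconvex.

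The walls in one family $\mc W_k$ have disjoint connected supports, so no two of them cross. They are therefore dual to a tree, on which $V^*$ acts cocompactly. An edge stabilizer acts properly on the boundary of a wall. It is thus commensurable with the group of that wall, and is quasiconvex. The region $D$ determines a vertex in each of these trees, and $S$ is the intersection of the stabilizers of these vertices. So $S$ is quasiconvex by (Q3) and (Q2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exit}]
Let $C$ be an $I$--chamber. We use downward induction on $I$. The group $V$ fixes a vertex of $T_i$ for each $i\in I$, so the hypothesis forces $j\notin I$. In particular there is nothing to prove when $I=\{1,\dots,s\}$.

The image of $C$ in $T_j$ is a $V$--invariant subtree, so it contains the axis of $V_p$. A vertex of the axis determines an $(I\cup\{j\})$--chamber $C'\subset C$. The two edges of the axis at this vertex correspond to hyperplanes $E_1,E_2$ which cross $C$ and bound $C'$. Put $V'=\Stab(C')\leq V$. Then $V'_p=V_p\cap\ker h_{j,p}$.

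By induction, Lemma \ref{l:families} applies to $C'$ with $\Theta=B_p$. Take the group $V^*$ and the families it provides. Block the horoballs $vB_p$ for $v\in V^*$, and choose $\mc Y_0$ as in (b).

The pieces of $E_1$ and $E_2$ lie in different clusters. Indeed, both hyperplanes cross the connected $\Gamma_p$--invariant graph $F_p$, so both pieces contain rays to $p$. Choose points $x,y$ on these rays, a bounded distance apart and so deep that the $\kappa$--neighborhood of $[x,y]$ lies in $B_p$. This neighborhood contains no junction, and Lemma \ref{l:sparse}(2) gives the assertion.

Apply Lemma \ref{l:boundary} to the cluster of $E_1$. We have $E_1^+\subset U$ and $E_2^+\cap U=\emptyset$. A path in $C$ from $E_1^+$ to $E_2^+$ thus crosses $\partial U$ an odd number of times. So it crosses some $\partial_DU$ an odd number of times. Each $E_i^+$ spans a connected subcomplex with no edge in $\partial U$. Hence $E_1^+$ and $E_2^+$ lie on opposite sides of $W_D$. If $g\in V_p$ has $h_{j,p}(g)\neq0$, then for every vertex $x$ and all large $n$, one of $g^{\pm n}x$ lies in $E_1^+$ and the other in $E_2^+$. This proves (2).

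An element of $A_D$ preserves $D$, so no wall of any $\mc W_k$ cuts it. By Lemma \ref{l:families}(2), a parabolic element of $A_D$ is conjugate in $V'$ into $V'_p$. This proves (1).
\end{proof}

\subsection{Walls through no cusp}
A \emph{closed wall} is a set $W$ of vertices of $X$, preserved by an aparabolic quasiconvex subgroup $A$, such that $\partial W$ is non-empty and consists of finitely many $A$--orbits. The set $\partial W$ accumulates only on $\Lambda A$. So each point of $\partial X\setminus\Lambda A$ has a neighborhood whose vertices all lie on one side of $W$. This divides $\partial X\setminus\Lambda A$ into two open sets. Theorem \ref{t:sep} follows from the next statement.

\begin{proposition}\label{p:closed}
Any two distinct points $\xi,\eta\in\partial X$ lie on opposite sides of a closed wall with $A\leq\Gamma$.
\end{proposition}

\begin{proof}
We first describe how to make closed walls. Apply Lemma \ref{l:families} to $C=\Sigma$ and a ball $\Theta$. Then apply Lemma \ref{l:boundary}, with choice (a), to any cluster. Every parabolic element of $\Gamma$ is cut by a wall of some $\mc W_k$, so each $A_D$ is aparabolic.

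For a parabolic point $p$, let $R_p$ be the set of vertices of $F_p$ which lie in some support. It is non-empty, because some wall cuts an element of $\Gamma_p$. By equivariance, every vertex of $F_p$ is uniformly close to $R_p$. If a support meets $F_p$, its hull is adjacent to $B_p$. So $R_p\subset U$ if $B_p$ belongs to the cluster, and $R_p\cap U=\emptyset$ otherwise.

Consider a path in $F_p$ with endpoints in $R_p$. Each of its maximal subpaths with vertices in $D$ also has endpoints in $R_p$, and so crosses $\partial U$ an even number of times. Hence $R_p$ lies on one side of $W_D$.

Now pull $W_D$ back by a $\Gamma$--equivariant map $G\to\Sigma^{(0)}$. Put the vertices of positive depth in the horoball at $p$ on the same side as $R_p$. The boundary of the resulting set lies within bounded distance of $\iota(\partial W_D)$, so this set is a closed wall. The point $p$ lies on the side of $R_p$.

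It remains to choose $\Theta$, $\mc W_0$, the cluster and $D$. Take vertices $x_n,y_n$ of $\Sigma$ with $\iota(x_n)\to\xi$ and $\iota(y_n)\to\eta$. By (Q5), combinatorial geodesics from $x_n$ to $y_n$ subconverge to a geodesic line $\alpha$. The ends of $\iota(\alpha)$ converge to $\xi$ and $\eta$. Otherwise, the subsegments joining far points of $\alpha$ to suitable $x_n$ or $y_n$ would contradict (Q5).

\begin{case}
One of the points, say $\xi$, is parabolic.
\end{case}
Fix $o\in B_\xi$. A ray from $o$ to $\eta$ has a vertex $y$ of depth $0$. Let $\Theta$ contain $y$, let $\mc W_0$ be empty, and take the cluster of $B_\xi$. Every piece is at distance at least $2L$ from $y$. Geodesics from $o$ to points near $\eta$ pass within $2\delta$ of $y$. So by Lemma \ref{l:sparse}(1) the cluster misses a neighborhood of $\eta$. In particular $\eta\notin\Lambda A_D$ for every $D$, and a tail of $\alpha$ tending to $\eta$ misses $U$.

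A path from $R_\xi\subset U$ to this tail crosses some $\partial_DU$ an odd number of times. The corresponding closed wall separates $\xi$ from $\eta$.

\begin{case}
Neither point is parabolic.
\end{case}
A ray to $\xi$ or $\eta$ has infinitely many vertices of depth $0$. A hull which accumulates at the endpoint of the ray passes uniformly close to all but finitely many of them. By Lemma \ref{l:hull}(1), only finitely many hyperplane carriers have hulls accumulating at $\xi$ or $\eta$. The line $\alpha$ crosses infinitely many hyperplanes, each exactly once. Choose one of them, $E$, whose carrier has a hull $\hat E$ accumulating at neither point.

Fix $o\in\hat E$. On rays from $o$ to $\xi$ and $\eta$, choose vertices $y_\xi$ and $y_\eta$ of depth $0$ at distance more than $2L$ from $\hat E$. Choose neighborhoods $O_\xi,O_\eta$ of $\xi,\eta$ such that geodesics from $o$ to their points pass within $2\delta$ of $y_\xi,y_\eta$ respectively. Let $\alpha_0$ be a finite subpath of $\alpha$ crossing $E$, such that $\iota$ sends its endpoints and the rest of $\alpha$ into $O_\xi\cup O_\eta$. Let $\Theta$ contain $y_\xi$, $y_\eta$ and $\iota(\alpha_0)$.

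Regard a half-space of $E$ as a wall supported on the carrier, and let $\mc W_0$ be its $V^*$--orbit. Since $\Stab(E)$ is separable, we may shrink $V^*$ so that no hull of $\mc W_0$ other than $\hat E$ comes within $2L$ of $\Theta$. Take the cluster of $\hat E$. As in Case 1 it misses $O_\xi\cup O_\eta$. So $\xi,\eta\notin\Lambda A_D$ for every $D$, and $\alpha$ meets $U$ only in the interior of $\alpha_0$.

The only wall of our families which $\alpha_0$ crosses is that of $E$. The part of $\alpha_0$ after this crossing lies in one region $D$, and the part before it lies in another. The part in $D$ starts in $U$ and ends outside $U$. Hence $\alpha$ crosses $\partial_DU$ an odd number of times, and the corresponding closed wall separates $\xi$ from $\eta$.
\end{proof}

\section{Cubulation and Long Fillings}\label{s:cub}

\subsection{The dual cube complex}
The compactness argument below is that of Bergeron and Wise \cite{BW12}.

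\begin{proof}[Proof of Theorem \ref{t:cub}]
The pairs of points of $\partial X$ joined by a geodesic through $1$ form a compact set. Every pair of distinct points has a translate in this set. Lying on opposite sides of a given closed wall is an open condition. So by Proposition \ref{p:closed} there are finitely many closed walls whose $G$--translates separate all pairs of distinct points. Regard these translates as partitions of $X^{(0)}$. Each edge lies in the boundary of finitely many of them. Let $\Omega$ be the dual CAT(0) cube complex \cite{Sa95,HrW14}. The stabilizer of a partition acts properly on its boundary, so it contains the group of the closed wall with finite index. This proves (1).

For each partition choose, equivariantly, a connected subgraph of $X$ which contains its boundary and is cocompact under its stabilizer. These subgraphs have bounded depth, form a locally finite family, and are uniformly quasiconvex by (Q4). If two partitions cross, their subgraphs meet. For a finite collection of pairwise intersecting, uniformly quasiconvex sets in a hyperbolic space, some point is uniformly close to all of them. (Take the set farthest from a base point, and its point nearest to the base point.) So there are finitely many $G$--orbits of collections of pairwise crossing partitions. Maximal such collections correspond to maximal cubes, so the action on $\Omega$ is cocompact.

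Let $g$ be loxodromic on $X$, and let $W$ be one of our closed walls separating its fixed points. Fix a vertex $x$. There is an $n_0$ such that $g^kW$ separates $g^{-n}x$ from $g^nx$ whenever $|k|\leq n-n_0$. These partitions are distinct, since no non-trivial power of $g$ preserves $W$. So $g$ has unbounded orbits in $\Omega$. A subgroup of $G$ without loxodromic elements is finite or lies in some $G_p$. Hence every infinite cell stabilizer lies in some $G_p$ and contains a parabolic element. Together with (1), this proves (2).

No partition separates two sufficiently deep vertices of the horoball at $p$. These vertices thus determine a vertex of $\Omega$ fixed by $G_p$. A parabolic element cannot fix two vertices, since then some non-trivial power would fix an edge. This proves (3).
\end{proof}

\subsection{Infinite peripheral quotients}

\begin{proof}[Proof of Theorem \ref{t:main} in general]
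Let the $N_i$ avoid the finite set needed for the argument in Section 1. Put $\bar G=G/K$ and $\bar\Omega=\Omega/K$. Since $P_i/N_i$ is finitely generated and virtually abelian, there is a finite index subgroup $N_i'\lhd P_i$ which contains $N_i$, avoids the same finite set, and has $N_i'/N_i$ free abelian. Let $G'=G/K'$ be the resulting filling. It is hyperbolic and acts geometrically on $\Omega'=\Omega/K'$. Both $\bar\Omega$ and $\Omega'$ are CAT(0).

By \cite{Ag13}, a finite index subgroup of $G'$ acts freely on $\Omega'$ with special quotient. Let $\bar G_0$ be its preimage in $\bar G$. In the action of $\bar G_0$ on $\bar\Omega$, vertex stabilizers are free abelian, possibly trivial, and all other cell stabilizers are trivial. So $\bar G_0$ is torsion free. The hyperplanes of $\bar\Omega/\bar G_0$ are embedded and two-sided.

Cut $\bar\Omega$ along one orbit of hyperplanes at a time, obtaining chambers as in Section \ref{s:walls}. The stabilizer of a chamber $C$ splits as a finite graph of groups. Its vertex groups are stabilizers of chambers at the next stage, and its edge groups are stabilizers of sets $C\cap E$, with $E$ a hyperplane. The chambers at the last stage are vertices.

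Away from vertices, $\bar\Omega\to\Omega'$ is a covering map. Hyperplanes are simply connected, so this map takes $E$ isomorphically to a hyperplane of $\Omega'$, and $C\cap E$ isomorphically to a convex subset of it. Each edge group therefore maps injectively onto an undistorted subgroup of $G'$. It follows that the edge group is undistorted in $\bar G$. It is also aparabolic, since parabolic elements have finite order in $G'$.

By (Q3) and (Q2), all chamber stabilizers are quasiconvex, and so are hyperbolic relative to free abelian subgroups. Start with the vertex stabilizers and apply Theorem \ref{t:hier} at each stage. We conclude that $\bar G_0$, and hence $\bar G$, is virtually compact special.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Quotients by powers}
\begin{proof}[Proof of Corollary \ref{c:powers}]
Let $P_i$ be the maximal cyclic subgroup containing $g_i$. These subgroups form a malnormal quasiconvex collection, so $G$ is hyperbolic relative to them. By \cite{Ag13}, $G$ is virtually compact special. For large $n_i$, Theorems \ref{t:main} and \ref{t:fill} apply to $N_i=\langle g_i^{n_i}\rangle$. The filling is thus virtually compact special, and $g_i$ has order $n_i$ in it. Being residually finite, it has a finite quotient into which all the groups $P_i/N_i$ inject.
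\end{proof}

\subsection{Arithmetic hyperbolic manifolds}
A non-uniform arithmetic lattice in $\mathrm{SO}(n,1)$ is hyperbolic relative to its cusp subgroups, with Bowditch boundary $\partial\HH^n$. It is virtually sparse special by \cite{BHW11,BW12}; see \cite[Theorem 7.4]{PS24}. It is therefore virtually compact special, by \cite[Theorem 15.13]{Wi21}.

\begin{proof}[Proof of Corollary \ref{c:mfds}]
The fundamental group of the filled manifold is the Dehn filling of $\pi_1M$ whose kernels are generated by the chosen slopes. A finite set of non-trivial elements meets only finitely many maximal cyclic subgroups of each cusp group. Exclude these slopes and apply Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cc}]
Let $A$ be given by Theorem \ref{t:sep}. It is geometrically finite \cite{Hr10} and has no parabolic elements, so it is convex cocompact. Its limit set separates $S^{n-1}$, and so has dimension at least $n-2$. By \cite{BM91}, the cohomological dimension of $A$ is at least $n-1$. It is at most $n-1$ because $\HH^n/A$ is a non-compact aspherical $n$--manifold.
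\end{proof}

\appendix
\section{On unions of sparse families}\label{a:sparse}

We prove Lemma \ref{l:sparse} by a local-to-global argument. It matters in Section \ref{s:walls} that the constants depend only on $\delta$ and $r$, since $L$ is chosen before any wall is constructed.

Write $Y^+$ for the $10\delta$--neighborhood of a piece $Y$. A \emph{route} consists of pieces $Y_1,\dots,Y_k$ and vertices $x_0,\dots,x_k$, with $x_{i-1},x_i\in Y_i^+$, such that $x_1,\dots,x_{k-1}$ lie in no blocked horoball. Its \emph{segments} are geodesics $[x_{i-1},x_i]$, and its length is the sum of their lengths. The pieces of a route lie in one cluster. Slimness of quadrilaterals gives the following.
\begin{quote}
$(*)$ A point of $[x_{i-1},x_i]$ at distance at least $20\delta$ from both endpoints is within $4\delta$ of $Y_i$.
\end{quote}

\begin{proof}[Proof of Lemma \ref{l:sparse}]
Let $\gamma$ be a shortest route from $x$ to $y$ with first piece $Y$ and last piece $Y'$. Merging segments does not increase length, so we may assume that consecutive pieces are distinct. The \emph{corners} $x_1,\dots,x_{k-1}$ are then junctions.

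Each junction $z$ is at distance more than $L$ from every blocked horoball. Otherwise $z$ has depth at most $2L$, and every piece within $10\delta$ of it belongs to $\mc Y_0$. By sparseness there is at most one such piece, a contradiction.

We claim that there is a $c=c(\delta,r)$ such that, for any $\ell$ and any $L\geq10(\ell+100\delta)$, every subpath $\beta$ of $\gamma$ of length at most $\ell$, with endpoints $u,v$, satisfies
\begin{equation}\label{e:local}
|\beta|\leq(r+2)\,d(u,v)+c.
\end{equation}
We may assume that $\beta$ contains a corner $z$. Extend $\beta$ by at most $40\delta$ at each end, so that each endpoint is either some $x_i$ or a point as in $(*)$. It suffices to prove \eqref{e:local} for the extended path, whose length is at most $\ell'=\ell+80\delta$. The ball $Z$ of radius $3\ell'$ about $z$ misses the blocked horoballs. So $\beta$ is itself a route, and any route from $u$ to $v$ can be substituted for it in $\gamma$. It is therefore a shortest route from $u$ to $v$.

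If $Z$ lies in some $B_p$, then $[u,v]$ is a route and we are done. Otherwise $Z$ has a vertex of depth at most $2L$. By sparseness, at most $r+2$ pieces come within $10\delta$ of $Z$. Cutting out repeated pieces, we obtain a shortest route from $u$ to $v$ with segments $\sigma_1,\dots,\sigma_t$, where $t\leq r+2$. It lies in $Z$.

Suppose that $i<j$, and that $a\in\sigma_i$ and $b\in\sigma_j$ are each at least $20\delta$ from the ends of their segments. Then $d(a,b)>2\delta$. For otherwise, by $(*)$, $a$ is within $10\delta$ of both corresponding pieces. We could then shorten the route by passing directly from $a$ to the end of $\sigma_j$.

By slimness of quadrilaterals, it follows that for $i\neq j$ the points of $\sigma_i$ within $(r+1)\delta$ of $\sigma_j$ form a set whose diameter is bounded in terms of $\delta$ and $r$. The points of $\sigma_i$ within $(r+1)\delta$ of $[u,v]$ form a set of diameter at most $d(u,v)+2(r+1)\delta$. These sets cover $\sigma_i$, since the segments and $[u,v]$ form a polygon with at most $r+3$ sides. So $|\sigma_i|$ exceeds $d(u,v)$ by at most a constant depending on $\delta$ and $r$. Summing over $i$ proves \eqref{e:local}.

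Now apply the local-to-global principle and stability for quasigeodesics \cite[Chapter 3]{CDP90}. They give $\ell$ and $\kappa_0$, depending only on $\delta$ and $r$, such that \eqref{e:local} forces $\gamma$ to lie within Hausdorff distance $\kappa_0$ of $[x,y]$. Put $\kappa=\kappa_0+30\delta$, and choose $L$ larger than $10(\ell+100\delta)$ and $100(\kappa+\delta)$. By $(*)$, $\gamma$ lies within $30\delta$ of the union of the cluster, which proves (1). If $Y\neq Y'$ then $\gamma$ has a corner, which proves (2).
\end{proof}

\end{document}
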